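\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{questions}[theorem]{Questions}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\br}{\underline{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SI}{\mathsf{SI}}
\newcommand{\Mat}{\mathsf{M}}
\newcommand{\Cl}{\mathsf{Cl}}
\newcommand{\ot}{\otimes}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}

\title{Multiplicity Obstructions and Support Rank Bounds\\ for Matrix Multiplication}
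\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give explicit representation theoretic obstructions which show that the border rank of $m\times m$ matrix multiplication is at least $2m^2-O(m^2/\log m)$. They are multiplicity obstructions, and each is a triple of rectangular partitions. The best bound previously obtained from obstructions was $\frac32m^2-O(1)$, due to B\"urgisser and Ikenmeyer. The proof rests on the fact that matrix multiplication satisfies no equation whose type has few columns and not too many rows in two of the three factors.

The bound of B\"urgisser and Ikenmeyer also holds for the support rank. We raise the lower bound on the border support rank of matrix multiplication from $2m^2-m$ to $2m^2+m-O(\log m)$.
\end{abstract}

\section{Introduction}

Geometric complexity theory (GCT)~\cite{MS} proposes to separate two orbit closures by comparing the representations in their coordinate rings. B\"urgisser and Ikenmeyer~\cite{BI11,BI13} carried this out for the border rank of the matrix multiplication tensor~$\MM_m$ and obtained $\br(\MM_m)\ge\frac32m^2-2$. Their bound has two features besides its value. It is certified by an explicit triple of partitions, and it depends only on the support of~$\MM_m$.

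Larger values have been reached by other methods. Landsberg and Ottaviani~\cite{LO} proved $2m^2-m$, and Landsberg and Micha{\l}ek~\cite{LM} proved $2m^2-\lceil\log_2m\rceil-1$. Neither proof compares multiplicities, and to our knowledge no family of obstructions with a constant above $\frac32$ has been found. Buhrman, Christandl, and Zuiddam~\cite{BCZ} extended the bound $2m^2-m$ to all tensors with the support of~$\MM_m$. The proof in~\cite{LM} uses symmetries that these tensors do not have. In this paper we improve the record for each of the two features.

We first show that the orbit closure of $\MM_m$ has the largest possible multiplicity, namely the Kronecker coefficient, at every sufficiently narrow type (Theorem~\ref{th:full}). The reason is that an equation of narrow type can be tested on direct sums of few distinct small tensors, and such sums are restrictions of $\MM_m$. Hence a single narrow equation for tensors of small border rank gives a strict inequality of multiplicities. The determinants of the Koszul flattenings of~\cite{LO} are such equations. This leads to obstructions for the bound $2m^2-O(m^2/\log m)$ (Theorem~\ref{th:obs}), without computing any multiplicity. For types of bounded width the constant~$2$ is optimal (Proposition~\ref{pro:limit}). Unlike those in~\cite{BI13}, our obstructions are not shown to be occurrence obstructions.

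Our second result is that every tensor with the support of $\MM_m$ has border rank at least $2m^2+m-O(\log m)$ (Theorem~\ref{th:supp}). For large $m$ this exceeds the bound of~\cite{LM} even for $\MM_m$ itself. We replace the exterior algebra in the Koszul flattening by the Clifford algebra of a quadric that passes through the points of a decomposition. This is combined with border substitution~\cite{BL,LM} and with the fixed point argument of border apolarity~\cite{BB}. Since only a torus of symmetries is available, we have no control over which quadratic monomials are missing in the limit. A probabilistic argument deals with this (Lemma~\ref{le:label}).

\section{Orbit Closures and Obstructions}

\subsection{Border Rank and Support Rank}

We work over $\C$. A \emph{restriction} of a tensor $w$ of order three is its image under a triple of linear maps. The rank of $w$ is the least $r$ such that $w$ is a restriction of the unit tensor $\EE_r=\sum_{i=1}^r\ket{iii}$. The \emph{border rank} $\br(w)$ is the least $r$ such that $w$ is a limit of tensors of rank at most~$r$.

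The tensors with the support of matrix multiplication are
\begin{equation}\label{eq:supp}
 w=\sum_{i,j,l=1}^m t_{ijl}\,\ket{ij}\ot\ket{jl}\ot\ket{li},\qquad t_{ijl}\in\C^\times .
\end{equation}
Taking all $t_{ijl}=1$ gives $\MM_m$. The least border rank of a tensor~\eqref{eq:supp} is the \emph{border support rank} $\br_s(\MM_m)$ of Cohn and Umans~\cite{CU}. Thus $\br_s(\MM_m)\le\br(\MM_m)$.

Let $r\ge m^2$, $V=\bigotimes^3\C^r$, and $G=\GL_r^3$, and view $\MM_m$ as an element of~$V$. The orbit closure $\overline{Gw}$ of $w\in V$ contains all restrictions of $w$ that lie in $V$. We have $\br(\MM_m)\le r$ iff $\overline{G\MM_m}\subseteq\overline{G\EE_r}$.

\subsection{Multiplicity Obstructions}

We refer to~\cite{BI11,BI13} for the following facts. The irreducible $G$-modules in $\C[V]_d$ are indexed by \emph{types} $\lambda=(\lambda^{(1)},\lambda^{(2)},\lambda^{(3)})$, which are triples of partitions of $d$ with lengths $\ell(\lambda^{(i)})\le r$. The highest weight vectors (HWVs) of type $\lambda$ form a space whose dimension is the Kronecker coefficient $k(\lambda)$. We choose the Borel subgroup so that these HWVs depend only on the first $\ell(\lambda^{(i)})$ coordinates of the $i$th factor. The multiplicity of $\lambda$ in the coordinate ring of $\overline{Gw}$ is
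\begin{equation}\label{eq:mult}
 \mult_\lambda(w)=k(\lambda)-\dim\{\text{HWVs of type $\lambda$ vanishing on all restrictions of }w\}.
\end{equation}

The type $\lambda$ is a \emph{multiplicity obstruction} if $\mult_\lambda(\MM_m)>\mult_\lambda(\EE_r)$. By Schur's lemma this implies $\br(\MM_m)>r$. There are two extreme cases, cf.~\cite{DIP,IK}. If $\mult_\lambda(\EE_r)=0$, one speaks of an \emph{occurrence obstruction}. If $\mult_\lambda(\MM_m)=k(\lambda)$, one speaks of a \emph{vanishing ideal occurrence obstruction}, since $\lambda$ then occurs in the ideal of $\overline{G\EE_r}$ but not in the ideal of $\overline{G\MM_m}$. The hook triples of~\cite{BI13} have $k(\lambda)=1$ and are of both kinds.

\section{Main Results}

\subsection{Narrow Types Have Full Multiplicity}

We write $n\times D$ for the rectangular partition with $n$ rows and $D$ columns.

\begin{theorem}\label{th:full}
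We have $\mult_\lambda(\MM_m)=k(\lambda)$ in each of the following cases.
\begin{enumerate}
\item[(1)] $\lambda^{(2)}=\lambda^{(3)}=n\times D$, $\ \ell(\lambda^{(1)})\le q$, and $n\le m^2-2qD^3m$.
\item[(2)] $\lambda^{(2)}$ and $\lambda^{(3)}$ are contained in $n\times D$, and $n\le m^2-2D^5m$.
\end{enumerate}
\end{theorem}

We prove this in Section~\ref{se:test}.

\subsection{Obstructions for Matrix Multiplication}

We identify a tensor in $\C^q\ot\C^n\ot\C^n$ with a tuple $X=(X_1,\dots,X_q)\in\Mat_n^q$ of $n\times n$ matrices. Let $\SI(q,n)$ be the ring of $\SL_n\times\SL_n$-invariant polynomials on $\Mat_n^q$. It is graded by \emph{weight}: $\SI(q,n)_D$ consists of the invariants of degree $nD$. The HWVs of type $(\mu,n\times D,n\times D)$ with $\ell(\mu)\le q$ lie in $\SI(q,n)_D$. For $X\in\Mat_n^q$ and $S\in\Mat_D^q$ put
\[
 \Phi(X,S):=\det\Big(\sum_{i=1}^qX_i\ot S_i\Big)=\Phi(S,X).
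\]
We use three known facts. Recall that the \emph{null cone} is the common zero set of the invariants of positive degree.
\begin{enumerate}
\item[(F1)] $\SI(q,n)_D$ is spanned by the polynomials $\Phi(\cdot,S)$ with $S\in\Mat_D^q$~\cite{DW,DZ,SV}.
\item[(F2)] If $S\in\Mat_D^q$ is not in the null cone and $n\ge D$, then $\Phi(X,S)\ne0$ for some $X\in\Mat_n^q$~\cite{DM}.
\item[(F3)] The ring $\SI(q,D)$ is Cohen--Macaulay~\cite{HR}, and its Hilbert series is a rational function of degree at most zero~\cite{Ke}.
\end{enumerate}

\begin{theorem}\label{th:obs}
Let $p\ge1$, $q=2p+1$, $D=\binom{2p+1}{p}$, and $m>2qD^3$. Put $n=m^2-2qD^3m$ and
\[
 \lambda=\big(q\times \tfrac{nD}{q},\ n\times D,\ n\times D\big).
\]
Then for every $r$ with $m^2\le r<\frac{2p+1}{p+1}\,n$ we have
\[
 \mult_\lambda(\EE_r)<\mult_\lambda(\MM_m)=k(\lambda).
\]
\end{theorem}

\begin{proof}
Note that $D/q$ is an integer, the $p$th Catalan number. The equality is Theorem~\ref{th:full}(1). By~\eqref{eq:mult} it remains to find one nonzero HWV of type $\lambda$ that vanishes on all tensors of rank at most~$r$.

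Following~\cite{LO}, let $K_i\colon\bigwedge^p\C^q\to\bigwedge^{p+1}\C^q$ be exterior multiplication by the $i$th basis vector. In the standard bases $K=(K_1,\dots,K_q)\in\Mat_D^q$. The polynomial $F=\Phi(\cdot,K)$ on $\Mat_n^q$ has degree $nD$ and is invariant under $\SL_q\times\SL_n\times\SL_n$. So it is a HWV of type $\lambda$, provided it is nonzero. We have $\sum_iK_i^*K_i=\sum_iK_iK_i^*=(p+1)I$. By the Kempf--Ness theorem~\cite{KN} the $\SL_D\times\SL_D$-orbit of $K$ is closed, so $K$ is not in the null cone. Since $n\ge m\ge D$, fact (F2) gives $F\ne0$.

If $X$ is a tensor of rank one, then the matrix $\sum_iX_i\ot K_i$ has rank $\binom{2p}{p}=\frac{p+1}{2p+1}D$. If $X$ has rank at most $r$, this matrix therefore has rank less than $nD$, and $F(X)=0$.
\end{proof}

\begin{corollary}
For all large $m$, the bound $\br(\MM_m)\ge2m^2-8m^2/\log_2m$ is certified by a vanishing ideal occurrence obstruction consisting of three rectangles.
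\end{corollary}

\begin{proof}
Take $p=\lfloor\frac17\log_2m\rfloor$. Then $D\le4^p\le m^{2/7}$, so $n=m^2-O(m^{13/7}\log m)$. Moreover $\frac{2p+1}{p+1}\ge2-7/\log_2m$.
\end{proof}

\subsection{Clifford Flattenings}

For a quadratic form $Q$ on a vector space $U$, the Clifford algebra $\Cl(Q)$ is generated by $U$ subject to $u^2=Q(u)$. The ordered squarefree monomials in a basis of $U$ form a basis of $\Cl(Q)$, and the structure constants are polynomials in $Q$. An $N\times N$ matrix $M$ over $\Cl(Q)$ acts linearly on $\Cl(Q)^N$. Let $\rk_Q(M)$ be the rank of this linear map divided by $\dim\Cl(Q)$. It is subadditive in $M$, and an upper bound on it is a Zariski closed condition on $(Q,M)$.

We regard $w\in A\ot\C^N\ot\C^N$ as an $N\times N$ matrix with entries in $A$. For a subspace $L\subseteq A$, let $w/L$ be its image with entries in $A/L$.

\begin{proposition}\label{pro:cliff}
Let $\br(w)\le s+\rho$, where $0\le s\le\dim A$ and $0\le\rho\le\binom{\dim A-s+1}{2}$. Let $T\subseteq\GL(A)\times\GL_N^2$ be a torus fixing~$w$. Then there are a $T$-stable subspace $L\subseteq A$ of dimension $s$ and a $T$-stable space $\mathcal I$ of quadratic forms on $A/L$, of codimension $\rho$, such that
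\begin{equation}\label{eq:adm}
 \rk_Q(w/L)\le\rho/2\qquad\text{for all }Q\in\mathcal I .
\end{equation}
\end{proposition}

\begin{proof}
The pairs $(L,\mathcal I)$ of the given dimensions form a projective variety, a Grassmann bundle over a Grassmannian. The triples $(w,L,\mathcal I)$ satisfying~\eqref{eq:adm} form a closed set, as one sees by choosing local frames for $A/L$ and $\mathcal I$. Hence the set of all $w$ for which some pair satisfies~\eqref{eq:adm} is closed.

This set contains every $w=\sum_{i=1}^{s+\rho}a_i\ot b_i\ot c_i$ with $a_1,\dots,a_s$ linearly independent. Indeed, let $L$ be the span of $a_1,\dots,a_s$, and choose $\mathcal I$ among the forms vanishing at the remaining $\rho$ vectors~$a_i$. For $Q\in\mathcal I$ each of these vectors has square zero in $\Cl(Q)$, so its term contributes at most $\frac12$ to $\rk_Q(w/L)$. The first $s$ terms contribute nothing.

Such tensors are dense among those of border rank at most $s+\rho$. So for the given $w$, the pairs satisfying~\eqref{eq:adm} form a nonempty closed $T$-stable subset of a projective variety. By Borel's fixed point theorem it contains a fixed point.
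\end{proof}

\subsection{Lower Bound for the Support Rank}

Let $H$ be a space with a basis $\xi_1,\bar\xi_1,\dots,\xi_h,\bar\xi_h$ and the quadratic form $Q_H(\sum x_\nu\xi_\nu+\bar x_\nu\bar\xi_\nu)=\sum x_\nu\bar x_\nu$. We call $\xi_\nu,\bar\xi_\nu$ a \emph{conjugate pair}. In $\Cl(Q_H)$ we have
\[
 \xi_\nu^2=\bar\xi_\nu^2=0,\qquad \xi_\nu\bar\xi_\nu+\bar\xi_\nu\xi_\nu=1,
\]
and basis vectors from different pairs anticommute.

The elements of $[m]\times[m]$ are called \emph{cells}. Suppose that some cells are declared \emph{deleted} and some unordered pairs of distinct cells are declared \emph{bad}. A \emph{labeling} is an $m\times m$ matrix $\Lambda$ whose entries are zero or basis vectors of such a space $H$, with every basis vector occurring. It is \emph{legal} if all deleted cells carry zero and no bad pair of cells carries a conjugate pair. The following combinatorial statement is proved in Section~\ref{se:label}.

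\begin{lemma}\label{le:label}
Let $m$ be sufficiently large, $\tau=\lceil\log_2(801m)\rceil$, and $\kappa=800\tau+2803$. If at most $m-\kappa$ cells are deleted and at most $4m^2$ pairs are bad, then there is a legal labeling $\Lambda$ with $\rk_{Q_H}(\Lambda)>m-\frac1{2m}$.
\end{lemma}

\begin{theorem}\label{th:supp}
We have $\br_s(\MM_m)\ge2m^2+m-O(\log m)$.
\end{theorem}

\begin{proof}
Let $m$ be large, $s=m-\kappa$, and $\rho=2m^2-1$. Suppose that a tensor $w$ as in~\eqref{eq:supp} has $\br(w)\le s+\rho$. It is fixed by the torus $T=(\C^\times)^m\times(\C^\times)^m$, where $(x,y)$ scales the basis vectors $\ket{ij}$, $\ket{jl}$, $\ket{li}$ of the three factors by $x_iy_j$, $y_j^{-1}$, $x_i^{-1}$, respectively. Take $L$ and $\mathcal I$ from Proposition~\ref{pro:cliff}, with $A=\C^{m\times m}$.

The weights of $T$ on $A$ are distinct, so $L$ is spanned by $s$ of the vectors $\ket{ij}$. Delete the corresponding cells. Each weight space of quadratic forms on $A/L$ is spanned by at most two monomials, and $\mathcal I$ contains all but at most $\rho$ of these weight spaces. Call a pair of undeleted cells bad if the product of their coordinates is not in $\mathcal I$. There are at most $2\rho<4m^2$ bad pairs. Let $\Lambda$ be the labeling given by Lemma~\ref{le:label}.

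The matrix $w$ is the direct sum of the $m$ matrices $w_l=(t_{ijl}\ket{ij})_{i,j}$. Fix $l$ and define a surjection $\varphi\colon A/L\to H$ by $\varphi\ket{ij}=t_{ijl}^{-1}\Lambda_{ij}$. Put $Q=Q_H\circ\varphi$. As $\Lambda$ is legal, every monomial of $Q$ lies in $\mathcal I$.

The kernel of $\varphi$ is the radical of $Q$. It generates a nilpotent ideal $J$ of $\Cl(Q)$, and each quotient $J^i/J^{i+1}$ is a free module over $\Cl(Q)/J=\Cl(Q_H)$. With respect to this filtration $w_l/L$ acts block triangularly, and it acts on the quotients as $\Lambda$ does. Therefore
\[
 \rk_Q(w_l/L)\ge\rk_{Q_H}(\Lambda)>m-\tfrac1{2m}.
\]
So for each $l$ the inequality $\rk_Q(w_l/L)>m-\frac1{2m}$ holds on a nonempty Zariski open subset of $\mathcal I$. A form $Q$ in the intersection of these $m$ subsets has $\rk_Q(w/L)>m^2-\frac12=\rho/2$, contrary to~\eqref{eq:adm}. Hence $\br(w)\ge2m^2+m-\kappa$.
\end{proof}

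\subsection{Comments and Open Questions}

\begin{example}
Already $p=2$ goes beyond the constant $\frac32$. With $n=m^2-10^4m$, the type $(5\times2n,\ n\times10,\ n\times10)$ certifies $\br(\MM_m)\ge\frac53n$ for large $m$.
\end{example}

No HWV of bounded width, and hence no obstruction of bounded width, gives a constant larger than~$2$. The proof is in Section~\ref{se:test}.

\begin{proposition}\label{pro:limit}
Fix $D$ and $\varepsilon>0$. If $n$ is large, $r\ge(2+\varepsilon)n$, and $\lambda^{(2)},\lambda^{(3)}$ are contained in $n\times D$, then $\mult_\lambda(\EE_r)=k(\lambda)$.
\end{proposition}

\begin{remark}
Lovitz~\cite{Lo} showed that linear flattenings cannot prove bounds above $2N-1$ in $\bigotimes^3\C^N$. Theorem~\ref{th:supp} is not subject to this barrier, because $L$ and $Q$ depend on the decomposition. The theorem also shows that the estimate $\br(\MM_{2^n})\le2^{2n+1}$ claimed in~\cite{Su} fails over $\C$ for large~$n$.
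\end{remark}

We were not able to settle the following.

\begin{questions}\mbox{}
\begin{enumerate}
\item[(1)] Are there occurrence obstructions proving $\br(\MM_m)\ge(\frac32+\varepsilon)m^2$ for some $\varepsilon>0$ and all large~$m$?
\item[(2)] Are there multiplicity obstructions proving a bound $(2+\varepsilon)m^2$?
\item[(3)] Is $\br_s(\MM_m)\ge(2+\varepsilon)m^2$ for some $\varepsilon>0$ and all large $m$?
\end{enumerate}
\end{questions}

\section{Test Tuples for Narrow HWVs}\label{se:test}

Here we prove Theorem~\ref{th:full} and Proposition~\ref{pro:limit}.

\subsection{A Consequence of the Hironaka Decomposition}

For $q$-tuples of square matrices, $X\oplus X'$ denotes the $q$-tuple of block diagonal matrices $X_i\oplus X_i'$. Clearly $\Phi(X\oplus X',S)=\Phi(X,S)\,\Phi(X',S)$. To study the invariants of large matrices, we use the symmetry of $\Phi$ and work with the invariants of small ones. The use of (F3) below is the standard one from the theory of degree bounds, cf.~\cite{De}.

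\begin{lemma}\label{le:test}
For all $q,D\ge1$ there are $h\le qD^2$ and $Y_1,\dots,Y_h\in\Mat_D^q$ with the following property. For every $n$, each nonzero $F\in\SI(q,n)_D$ is nonzero at some tuple
\begin{equation}\label{eq:test}
 X=Z\oplus Y_1^{\oplus e_1}\oplus\dots\oplus Y_h^{\oplus e_h}\in\Mat_n^q,
\end{equation}
where $e_j\ge0$ and the matrices in $Z$ have size at most $hD$.
\end{lemma}

\begin{proof}
Let $\mathcal R=\SI(q,D)$, graded by weight, and let $h\le qD^2$ be its Krull dimension. We choose $Y_1,\dots,Y_h$ so that the $f_j=\Phi(Y_j,\cdot)\in\mathcal R_D$ form a homogeneous system of parameters. Suppose that $j<h$ and that the zero set of $f_1,\dots,f_j$ in the affine cone $\operatorname{Spec}\mathcal R$ has dimension $h-j$. On each of its components pick a point other than the vertex. By (F2), for each of these points the $Y\in\Mat_D^q$ such that $\Phi(Y,\cdot)$ does not vanish there form a nonempty open set. Any $Y_{j+1}$ in the intersection of these sets lowers the dimension by one.

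By (F3), $\mathcal R$ is a free module over $\C[f_1,\dots,f_h]$ with homogeneous generators, say of weights $z_1,z_2,\dots$. Its Hilbert series is $\sum_it^{z_i}/(1-t^D)^h$. This has degree at most zero, so all $z_i\le hD$. By (F1), a generator of weight $z$ is a linear combination of polynomials $\Phi(Z,\cdot)$ with $Z\in\Mat_z^q$. Hence $\mathcal R_n$ is spanned by the products $\Phi(Z,\cdot)f_1^{e_1}\cdots f_h^{e_h}$ of weight $n$. These are the polynomials $\Phi(X,\cdot)$ with $X$ of the form~\eqref{eq:test}.

Now let $F\in\SI(q,n)_D$. By (F1) we can write $F=\sum_\nu c_\nu\Phi(\cdot,S_\nu)$ with $S_\nu\in\Mat_D^q$. The linear form $f\mapsto\sum_\nu c_\nu f(S_\nu)$ on $\mathcal R_n$ sends $\Phi(X,\cdot)$ to $F(X)$, for every $X\in\Mat_n^q$. If $F$ vanishes at all tuples~\eqref{eq:test}, then this linear form is zero, and so $F=0$.
\end{proof}

\subsection{Reduction to Rectangles}

\begin{lemma}\label{le:rect}
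Let $\lambda^{(2)},\lambda^{(3)}$ be contained in $n\times D$. If a nonzero HWV of type $\lambda$ vanishes on all restrictions of a tensor $w$, then so does some nonzero $F\in\SI(D^2,n)_D$.
\end{lemma}

\begin{proof}
The HWV is a polynomial on $\Mat_n^q$ for some $q$. Under $\GL_n\times\GL_n$ it generates an irreducible module $\mathcal V$ of type $(\lambda^{(2)},\lambda^{(3)})$, which vanishes on all restrictions of $w$. The complements of $\lambda^{(2)}$ and $\lambda^{(3)}$ in $n\times D$ have the same size $q'$. By Schur--Weyl duality, the multilinear functions on $\Mat_n^{q'}$ contain a module $\mathcal V'$ whose type is this pair of complements. Then $\mathcal V\ot\mathcal V'\subseteq\C[\Mat_n^{q+q'}]$ contains a nonzero $\SL_n\times\SL_n$-invariant. It has weight $D$ and vanishes on all restrictions of~$w$.

The elements of $\SI(q+q',n)_D$ that vanish on all restrictions of $w$ thus form a nonzero $\GL_{q+q'}$-module. Let $F$ be a HWV in it, of type $\mu$. Transposing two partitions does not change a Kronecker coefficient, so
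\[
 k(\mu,D\times n,D\times n)=k(\mu,n\times D,n\times D)>0 .
\]
Since $k(\mu,\nu,\pi)>0$ implies $\ell(\mu)\le\ell(\nu)\ell(\pi)$, we get $\ell(\mu)\le D^2$. So $F$ depends on at most $D^2$ of the matrices.
\end{proof}

\subsection{Proof of Theorem~\ref{th:full}}

Let $n\le m^2-2qD^3m$. We show that every tuple $X$ of the form~\eqref{eq:test} is a restriction of $\MM_m$. Put
\[
 X'=Z\oplus Y_1^{\oplus\lceil e_1/m\rceil}\oplus\dots\oplus Y_h^{\oplus\lceil e_h/m\rceil}.
\]
Its matrices have size at most $hD+n/m+hD\le m$, and we pad them with zeros to size $m$. Apply the linear map $\ket{ij}\mapsto\sum_{\nu=1}^q(X'_\nu)_{ij}\ket{\nu}$ to the first factor of $\MM_m$. The result is $(X')^{\oplus m}$, and $X$ arises from it by deleting and permuting diagonal blocks.

By Lemma~\ref{le:test}, no nonzero element of $\SI(q,n)_D$ vanishes on all restrictions of $\MM_m$. Part~(1) now follows from~\eqref{eq:mult}. Part~(2) follows by taking $q=D^2$ and using Lemma~\ref{le:rect}.\qed

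\subsection{Proof of Proposition~\ref{pro:limit}}

Put $q=D^2$. By Lemmas~\ref{le:test} and~\ref{le:rect} it suffices to show that the tuples~\eqref{eq:test} have tensor rank at most $(2+\varepsilon)n$ for large $n$.

Let $\mathcal P_d$ be the space of polynomials of degree at most $d$ in $x_1,\dots,x_q$. For $Y=(Y^1,\dots,Y^q)\in\Mat_D^q$ consider the differential operator $P=\sum_iY^i\,\partial/\partial x_i$. If $\alpha=\sum_i\alpha_ix_i$ and $g\in\mathcal P_d^D$, then
\[
 P(\alpha g)-\alpha\,Pg=\sum_i\alpha_iY^ig .
\]
As a bilinear map in $(\alpha,g)$, the right side is the tensor $Y^{\oplus\dim\mathcal P_d}$. By evaluation and interpolation, each term on the left has rank at most $D\dim\mathcal P_{d+1}$. Since $\dim\mathcal P_{d+1}/\dim\mathcal P_{d-1}\to1$, the rank of $Y^{\oplus e}$ is at most $(2+\frac\varepsilon2)De+O(1)$ for all $e$, with a constant depending only on $D$ and $\varepsilon$. The number $h$ and the size of $Z$ are bounded in terms of $D$. So a tuple~\eqref{eq:test} has rank at most $(2+\frac\varepsilon2)n+O(1)$.\qed

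\section{Proof of Lemma~\ref{le:label}}\label{se:label}

We cover all but a bounded number of rows and columns by small invertible blocks. The remaining rows and columns are then matched in pairs, and each pair is attached to $\tau$ of the blocks.

\subsection{Choosing a Tiling}

A \emph{tiling} consists of partitions of the rows into sets $I_g$ and of the columns into sets $J_g$ with $|I_g|=|J_g|=2$, except that one pair of sets has size three if $m$ is odd. The sets $I_g\times J_g$ are the \emph{tiles}. The \emph{lines} of a tile are the full rows and columns that meet it.

A tile is \emph{faulty} if it contains a deleted cell or both cells of a bad pair. A cell $(i',j')$ is \emph{spoiled} if it is deleted, or if it forms a bad pair with a cell $(i,j)$ such that $(i',j)$ or $(i,j')$ lies in a tile.

\begin{claim}\label{cl:tiling}
There is a tiling with at most $100$ faulty tiles, all of size two, and at most $150m$ spoiled cells.
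\end{claim}

\begin{proof}
Apply independent uniformly random permutations to the rows and to the columns of a fixed tiling. A given cell lies in a tile with probability at most $3/m$. Two given cells lie in a common tile with probability at most $\frac3m\cdot\frac2{m-1}\le7/m^2$. So the expected number of faulty tiles is at most $3+28=31$. A given bad pair spoils its two cells with probability at most $6/m$, so the expected number of spoiled cells is at most $m+48m=49m$.

The tile of size three contains a given cell with probability $9/m^2$, and two given cells with probability $O(m^{-3})$. It is therefore faulty with probability $O(1/m)$. By Markov's inequality, the probability that one of the three requirements fails is at most $\frac{31}{100}+\frac{49}{150}+O(1/m)<1$.
\end{proof}

\subsection{Attaching the Faulty Lines}

Fix a tiling as in Claim~\ref{cl:tiling}. Each cell lies on the lines of at most two tiles, so at most $m/4$ tiles have more than $1200$ spoiled cells on their lines. As $m$ is large, we can assign to each faulty tile its own \emph{helper}: a tile of size two that is not faulty and has at most $1200$ spoiled cells on its lines. Tiles that are neither faulty nor helpers are called \emph{ordinary}.

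Match the two rows of each faulty tile with the two columns of its helper, and its two columns with the two rows of its helper. We call each matched pair of a row and a column a \emph{cross}. There are at most $400$ crosses. Every row and every column belongs to exactly one cross or ordinary tile.

Consider a cross made of a row $i$ of a faulty tile and a column $j'$ of its helper. An ordinary tile $I_g\times J_g$ of size two is \emph{usable} for this cross if
\begin{itemize}
\item some cell $(i,j)$ with $j\in J_g$ is not deleted, and
\item neither of the two cells $(i',j')$ with $i'\in I_g$ is spoiled.
\end{itemize}
We fix one such cell $(i,j)$, and we call it and the two cells $(i',j')$ the \emph{links} between the cross and the tile. No link is deleted. Moreover, the pairs $\{(i,j),(i',j')\}$ are not bad, because $(i',j)$ lies in a tile and $(i',j')$ is not spoiled.

Row $i$ has at least $\kappa$ undeleted cells. So the number of usable tiles is at least
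\[
 \frac{\kappa-3}{2}-200-1200=400\tau .
\]
For a cross made of a faulty column and a helper row we use the transposed definitions, and the same count holds. We can therefore greedily assign $\tau$ usable tiles to each cross, with no tile assigned twice.

\subsection{The Labeling and its Rank}

Label each ordinary tile by the matrix $\Gamma=\xi I+\bar\xi P$, where $P$ is the cyclic shift matrix and $\xi,\bar\xi$ is a conjugate pair used nowhere else. For each tile assigned to a cross, take a further new conjugate pair $\theta,\bar\theta$. Put $\theta$ on the links in the row of the cross and $\bar\theta$ on the links in its column. All other cells get zero. This labeling $\Lambda$ is legal, since ordinary tiles are not faulty and by the properties of links just noted.

We have $\Gamma^2=(\xi\bar\xi+\bar\xi\xi)P=P$. Hence $\Gamma$ is invertible with $\Gamma^{-1}=\xi P^{-1}+\bar\xi I$. Every row and every column of $\Gamma^{-1}$ sums to $e=\xi+\bar\xi$, and $e^2=1$.

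After permuting rows and columns, $\Lambda$ is block diagonal. There is an invertible block for each unassigned ordinary tile. There is also one block for each cross together with its $\tau$ tiles, namely
\[
 B=\begin{pmatrix}
 0&\theta_1u_1^{\mathsf T}&\cdots&\theta_\tau u_\tau^{\mathsf T}\\
 \bar\theta_1v_1&\Gamma_1&&\\
 \vdots&&\ddots&\\
 \bar\theta_\tau v_\tau&&&\Gamma_\tau
 \end{pmatrix}.
\]
Here one of $u_\nu,v_\nu\in\C^2$ is a standard basis vector and the other is $(1,1)^{\mathsf T}$.

\begin{claim}
We have $\rk_{Q_H}(B)\ge2\tau+1-2^{-\tau}$.
\end{claim}

\begin{proof}
Since $u_\nu^{\mathsf T}\Gamma_\nu^{-1}v_\nu=e_\nu$, the Schur complement of the blocks $\Gamma_\nu$ is
\[
 \sigma=-\sum_{\nu=1}^\tau\theta_\nu e_\nu\bar\theta_\nu=\sum_{\nu=1}^\tau e_\nu n_\nu,
 \qquad n_\nu:=\theta_\nu\bar\theta_\nu .
\]
The $n_\nu$ are idempotents that commute with each other and with all $e_\mu$, while the $e_\nu$ anticommute pairwise. Hence $\sigma^2=\sum_\nu n_\nu$. The kernel of $\sigma$ is thus contained in the common kernel of the $n_\nu$.

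The algebra $\Cl(Q_H)$ is a tensor product of $2\times2$ matrix algebras, one for each conjugate pair, and the $n_\nu$ are rank one projections in distinct factors. So their common kernel has dimension $2^{-\tau}\dim\Cl(Q_H)$.
\end{proof}

Summing over the crosses gives $\rk_{Q_H}(\Lambda)\ge m-400\cdot2^{-\tau}>m-\frac1{2m}$. This proves Lemma~\ref{le:label}.\qed

\end{document}
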